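\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\diff}{\operatorname{Diff}}
\newcommand{\dw}{\operatorname{Diff}^1_{\omega}(M)}
\newcommand{\ph}{\mathcal{PH}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cU}{\mathcal U}
\newcommand{\R}{\mathbb R}
\newcommand{\bE}{\mathbb E}
\newcommand{\bK}{\mathbb K}
\newcommand{\df}{\mathfrak d}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\htop}{h_{top}}
\newcommand{\hor}{h_{hor}}
\newcommand{\eps}{\varepsilon}

\title[Entropy of $C^1$-generic diffeomorphisms]{Approximation by Horseshoes and an Entropy Formula for $C^1$-Generic Symplectic Diffeomorphisms}
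\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the topological entropy of a $C^1$-generic symplectic diffeomorphism in any dimension. It is the maximum, over invariant measures, of the entropy along the strong unstable foliation plus the sum of the positive Lyapunov exponents in the unbreakable center. In the partially hyperbolic case only lower bounds by central exponents were known. The proof rests on a result that also holds for volume-preserving and dissipative systems: every $C^1$ diffeomorphism $f$ is approximated by diffeomorphisms having horseshoes with entropy almost as large as that of $f$. Consequently, a $C^1$-generic diffeomorphism is a continuity point of the topological entropy and satisfies Shub's entropy conjecture.
\end{abstract}

\maketitle

\section{Introduction}

Topological entropy and Lyapunov exponents both describe how fast a diffeomorphism $f$ pulls orbits apart. Let
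$$B_n(x,r)=\{y: d(f^tx,f^ty)<r \text{ for } 0\le t<n\},$$
and call a set \emph{$(n,r)$-separated} if $y\notin B_n(x,r)$ for any two distinct points $x,y$ of it. The \emph{topological entropy} $\htop(f)$ is the exponential growth rate in $n$ of the largest cardinality of such a set, in the limit $r\to0$. The \emph{Lyapunov exponents} of an ergodic measure are the almost sure limits $\lambda_i=\lim\frac1n\log s_i(Df^n(x))$, where $s_1\ge s_2\ge\cdots$ denote singular values.

Ruelle's inequality bounds entropy from above by exponents. For generic symplectic diffeomorphisms there are also bounds from below. Our main result, Theorem~\ref{t.formula}, replaces these bounds by an identity. We first give the definitions and a preliminary theorem.

\smallskip

Throughout, $M$ is a closed connected manifold of dimension $D\ge2$. The symbol $\cD$ stands either for $\diff^1(M)$ or for the space $\dw$ of $C^1$ diffeomorphisms preserving a smooth volume or symplectic form $\omega$. A \emph{horseshoe} is a transitive, locally maximal hyperbolic Cantor set. Let $\hor(f)$ be the supremum of the entropies of the horseshoes of $f$, or $0$ if there are none. Since horseshoes persist, $\hor$ is lower semicontinuous.

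\begin{mainthm}\label{t.horseshoe}
For every $f\in\cD$, every neighborhood $\cU\subset\cD$ of $f$ and every $\eps>0$, there is a $C^\infty$ diffeomorphism $g\in\cU$ with $\hor(g)>\htop(f)-\eps$.
\end{mainthm}

\begin{corollary}\label{c.generic}
Every $f$ in a residual subset of $\cD$ has the following properties:
\begin{itemize}
\item[a)] $\htop(f)=\hor(f)$;
\item[b)] $\htop\colon\cD\to\R$ is continuous at $f$;
\item[c)] $\htop(f)$ is at least the logarithm of the spectral radius of $f_*$ on $H_*(M,\R)$.
\end{itemize}
\end{corollary}

Let us recall what was known. Katok \cite{Ka} found horseshoes carrying almost all the entropy of a hyperbolic measure of a $C^{1+\alpha}$ diffeomorphism; see Gelfert \cite{Ge} for $C^1$ maps with domination. Wu and Liu \cite{WL} obtained the approximation in Theorem~\ref{t.horseshoe} on surfaces. Buzzi, Crovisier and Fisher \cite{BCF} proved a) and b) for conservative diffeomorphisms without a dominated splitting, and asked whether a) holds when there is one. The corollary answers this question. Item c) is the inequality conjectured by Shub. It holds for $C^\infty$ maps \cite{Yo} and away from homoclinic tangencies \cite{LVY}, and a non-invertible $C^1$ counterexample has recently been announced \cite{OA}.

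\medskip

Now let $\omega$ be symplectic and $D=2d$. If $f\in\dw$ has a dominated splitting, then it is partially hyperbolic \cite{BV}: there is a dominated splitting $TM=E^s\oplus E^c\oplus E^u$ with $E^s$ contracted, $E^u$ expanded and $\dim E^s=\dim E^u$. We always take $E^c$ of the smallest possible dimension $2m$. It then has no dominated splitting, and is called the \emph{unbreakable center} in \cite{CH}. For Anosov diffeomorphisms $m=0$. In the absence of domination we put $E^c=TM$ and $m=d$. Let $\ph(m)$ be the interior of the set of diffeomorphisms with a given value of $m$. Since $m$ is upper semicontinuous, $\ph(0)\cup\dots\cup\ph(d)$ is open and dense.

For an invariant probability measure $\mu$, let $\Lambda^c(f,\mu)$ be the integral of the sum of the positive exponents along $E^c$, counted with multiplicity. Let $h^u_\mu(f)$ be the entropy of $\mu$ along the strong unstable foliation \cite{LY,HHW}, with $h^u_\mu(f)=0$ if $m=d$.

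Newhouse \cite{N} for surfaces, and Catalan and Tahzibi \cite{CT} in any dimension, bounded the entropy of a generic non-Anosov $f$ from below by the smallest positive exponent of any hyperbolic periodic orbit. Catalan and Horita \cite{CH} proved that $\htop(f)\ge S_m(f)$, the supremum of the largest central exponent of these orbits. The best bound so far is due to Buzzi, Crovisier and Fisher.

\begin{theorem}[{\cite[Theorem 4]{BCF}}]\label{t.bcf}
For generic $f\in\ph(m)$, $0<m\le d$, the tail entropy equals $\sup_p\Lambda^c(f,\mu_p)$, where $\mu_p$ runs over the periodic measures. In particular,
$$\htop(f)\ge\sup_p\Lambda^c(f,\mu_p)\ge S_m(f).$$
\end{theorem}

For $m=d$ the first inequality is an equality \cite{BCF,C}, and Catalan \cite{C} asked what happens for $0<m<d$. There the bound can be far from sharp. Near the product of an Anosov automorphism with the identity it is close to zero, while the entropy is not. The following theorem gives the exact value for all $m$.

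\begin{mainthm}\label{t.formula}
There is a residual set $\mathcal R\subset\diff^1_\omega(M^{2d})$, $d\ge1$, such that every $f\in\mathcal R$ satisfies
$$\htop(f)=\max\big\{h^u_\mu(f)+\Lambda^c(f,\mu)\ :\ \mu\text{ is an ergodic measure of }f\big\}.$$
\end{mainthm}

Periodic measures have $h^u_\mu=0$, so the earlier bounds come from restricting this maximum to them. The theorem says that the entropy of the center is added to that of the strong unstable direction. We do not determine whether the first inequality in Theorem~\ref{t.bcf} is always strict when $0<m<d$.

\medskip

Section~\ref{s.prelim} collects the perturbation and recurrence lemmas, and Section~\ref{s.A} proves Theorem~\ref{t.horseshoe}. In Section~\ref{s.B} we reduce Theorem~\ref{t.formula} to Proposition~\ref{p.main}. That proposition is proved in Section~\ref{s.main}, using the properties of strong unstable manifolds obtained in Section~\ref{s.leaves}.

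\medskip

We close the introduction with a sketch of the proofs. For Theorem~\ref{t.horseshoe} we take exponentially many orbit segments that make a first return to a small cube, as in Katok's construction and Ma\~n\'e's ergodic closing lemma \cite{Ma}. Since $f$ is only $C^1$, these segments cannot be shadowed directly. We therefore smooth $f$ and add a sparse random perturbation. On average, the new map has almost as many segments, now with subexponential estimates. Many of them agree to high precision at their end and along a short initial part. A single perturbation then closes all of these, by Pugh's method \cite{PR}, and makes every concatenation hyperbolic.

For Theorem~\ref{t.formula}, suppose that $h^u_\mu+\Lambda^c$ exceeds the entropy and that $h^u_\mu>0$. Then one unstable leaf contains many more strongly expanded points than Kozlovski's volume formula \cite{Ko} allows on average. Independent random displacements of these points make such an alignment unlikely. Estimating a high moment rules it out on all leaves at once. This is a form of the transversality method of fractal geometry; compare \cite{Ts}.

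\section{Preliminaries}\label{s.prelim}

We fix a Riemannian metric, compatible with $\omega$ in the symplectic case and with volume $\omega$ in the volume-preserving case. We also fix charts $\chi_p$ centered at the points $p\in M$, isometric at the origin and uniformly bounded in every $C^j$ norm, in which $\omega$ is standard. The number $\Theta\ge2$ bounds $\|Dg^{\pm1}\|$ for all maps $g$ under consideration. For a linear map $A$ we put
$$w(A)=\prod_i\max(1,s_i(A))=\max_j\|{\textstyle\bigwedge^j}A\|.$$

\subsection{Local perturbations and smoothing}
Let $\mathbb G$ be $Sp(2d,\R)$ in the symplectic case and $SL(D,\R)$ otherwise.

\begin{lemma}\label{l.local}
Let $r,\eta>0$ be small, $p\in M$, $P\in\mathbb G$ and $b\in\R^D$, with $\|P-I\|+|b|/r\le\eta$. There is a smooth $\phi\in\cD$, supported in $B(p,r)$, which in the chart $\chi_p$ equals $v\mapsto Pv+b$ on $B(p,r/2)$. Its $C^j$ distance to the identity is at most $C_j\eta r^{1-j}$, where $C_j$ depends only on $M$ and $j$.
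\end{lemma}

\begin{proof}
Rescale the chart so that $r=1$. The affine map is the time-one map of an affine vector field of size $O(\eta)$ that is Hamiltonian or divergence-free. Multiply its Hamiltonian, or its potential $(D-2)$-form, by a bump function and take the time-one map.
\end{proof}

The proof works for any other metric as well. Smooth maps are dense in $\dw$ by theorems of Zehnder \cite{Ze} and Avila \cite{Av}. We need a quantitative version, which we derive from de Rham's smoothing operators \cite{dR} and Moser's trick.

\begin{lemma}\label{l.smooth}
For every $f\in\cD$ there are $C^\infty$ diffeomorphisms $f_\rho\in\cD$ such that, as $\rho\to0$,
$$d_{C^0}(f_\rho,f)=o(\rho),\qquad d_{C^1}(f_\rho,f)=o(1),\qquad\|f_\rho\|_{C^2}=O(1/\rho).$$
\end{lemma}

\begin{proof}
Take finitely many smooth vector fields $X_i$ spanning $TM$. Let $\tau_\theta$ be the time-one map of $X_\theta=\sum\theta_iX_i$, and let $\varphi$ be an even, smooth, compactly supported probability density. On differential forms define
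$$S_\rho\alpha=\int\tau_{\rho\theta}^*\alpha\;\varphi(\theta)\,d\theta,\qquad K_\rho\alpha=\rho\int\!\!\int_0^1\tau_{s\rho\theta}^*\,i_{X_\theta}\alpha\;ds\,\varphi(\theta)\,d\theta.$$
Then $S_\rho$ commutes with $d$, and Cartan's formula gives $S_\rho-\mathrm{id}=dK_\rho+K_\rho d$. Clearly $\|K_\rho\alpha\|_{C^j}\le C_j\rho\|\alpha\|_{C^j}$. Since $\theta\mapsto\tau_\theta(x)$ is a submersion near $0$, a change of variables gives $\|S_\rho\alpha\|_{C^j}\le C_j\rho^{-j}\|\alpha\|_{C^0}$. Approximating by smooth forms, we get $\|S_\rho\alpha\|_{C^j}=o(\rho^{-j})$ for each fixed continuous $\alpha$ and each $j\ge1$.

Embed $M$ in a Euclidean space, with tubular retraction $\pi$, and put $F=\pi\circ S_\rho f$. As $f$ is $C^1$ and $\varphi$ is even, $d_{C^0}(F,f)=o(\rho)$. From $dS_\rho f=S_\rho\,df$ we get $d_{C^1}(F,f)=o(1)$ and $\|F\|_{C^{j+1}}=o(\rho^{-j})$ for $j\ge1$. If $\cD=\diff^1(M)$, take $f_\rho=F$.

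Otherwise put $\xi=F^*\omega-\omega=F^*\omega-f^*\omega$. This smooth closed form satisfies $\|\xi\|_{C^j}=o(\rho^{-j})$ for $j\ge0$. Let $F_s=\pi((1-s)f+sF)$. The homotopy formula gives $\xi=d\alpha$ in the sense of distributions, where
$$\alpha=\int_0^1F_s^*(i_{\partial_sF_s}\omega)\,ds$$
is continuous and $\|\alpha\|_{C^0}=o(\rho)$. The smooth form $\tilde\alpha=S_\rho\alpha-K_\rho\xi$ therefore satisfies
$$d\tilde\alpha=S_\rho\xi-dK_\rho\xi=\xi,\qquad\|\tilde\alpha\|_{C^j}=o(\rho^{1-j}).$$
Define $Y_s$ by $i_{Y_s}(\omega+s\xi)=-\tilde\alpha$. Then $\|Y_s\|_{C^j}=o(\rho^{1-j})$ for $j=0,1,2$. The time-one map $\psi$ of $Y_s$ is thus $o(\rho^{1-j})$-close to the identity in $C^j$, and $\psi^*(\omega+\xi)=\omega$. Take $f_\rho=F\circ\psi$.
\end{proof}

\subsection{Linear perturbations}\label{ss.linear}
Fix $1\le l<D$, with $l=d$ in the symplectic case. A \emph{plane} is an $l$-dimensional subspace of a tangent space. In the symplectic case, planes are required to be Lagrangian and linear maps to be symplectic. Let $\bK$ be $U(d)$ in that case and $SO(D)$ otherwise; it acts transitively on planes. Let $\bK_\eta$ be the $\eta$-neighborhood of $I$ in $\bK$, with normalized Haar measure.

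For an isomorphism $A\colon V\to V'$ and a plane $L\subset V$, define the \emph{defect}
$$\df(A,L)=\max\big(\|A^{-1}|AL\|,\ \|A\colon V/L\to V'/AL\|\big).$$
It is small when $A$ expands $L$ and contracts the quotient. It satisfies $\df(BA,L)\le\df(B,AL)\,\df(A,L)$. By the min-max principle,
$$\df(A,L)\ge\df(A):=\max\big(1/s_l(A),\,s_{l+1}(A)\big).$$

\begin{lemma}\label{l.rotate}
For each $\eta>0$ there is $c_\eta>0$ such that, for all $A$ and $L$, a random $R\in\bK_\eta$ satisfies with probability at least $1/2$
$$\df(A,RL)\le\df(A)/c_\eta,\qquad|\det(A|RL)|\ge c_\eta\,s_1(A)\cdots s_l(A).$$
\end{lemma}

\begin{proof}
The first $l$ right singular vectors of $A$ can be chosen to span a plane $U$. The determinant of the orthogonal projection $\pr_U|RL$ is analytic in $R$ and not identically zero, so it vanishes only on a null set. The pairs $(L,U)$ form a compact set. Hence there is $c=c(\eta)>0$ such that, with probability at least $1/2$, we have $|\pr_Uv|\ge c|v|$ on $RL$.

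As $A\pr_U=\pr_{AU}A$, this gives $|Av|\ge cs_l|v|$ on $RL$ and $|\det(A|RL)|\ge c^ls_1\cdots s_l$. Also, every $v$ is congruent modulo $RL$ to some $v'\in U^\perp$ with $|v'|\le d(v,RL)/c$, and $|Av'|\le s_{l+1}|v'|$. Take $c_\eta=c^l$.
\end{proof}

\begin{lemma}\label{l.head}
Let $\eta$ be small, let $A=A_{n-1}\cdots A_0$, and let $L,L'$ be planes in the domain of $A$. Suppose that $\kappa=e^{-\eta n/D}\df(A,L)$ is small enough in terms of $\eta$. Then there are $P_0,\dots,P_n\in\mathbb G$ with $\|P_t-I\|\le4\eta$ such that $B=P_nA_{n-1}P_{n-1}\cdots A_0P_0$ satisfies
$$BL'=AL,\qquad\df(B,L')\le\kappa/c_\eta.$$
\end{lemma}

\begin{proof}
Let $L_t=A_{t-1}\cdots A_0L$. Precompose each $A_t$ with the element of $\mathbb G$ equal to $e^{\eta/l}$ on $L_t$ and to $e^{-\eta/(D-l)}$ on $L_t^\perp$. The resulting product $B_0$ satisfies $B_0L=AL$ and $\df(B_0)\le\df(B_0,L)\le\kappa$. By Lemma~\ref{l.rotate} there is $R\in\bK_\eta$ with $\df(B_0,RL')\le\kappa/c_\eta$.

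Let $U'$ be the span of the first $l$ left singular vectors of $B_0$. For a unit vector $v$ in $L$ or in $RL'$, we have $|B_0v|\ge c_\eta/\kappa$ and $d(B_0v,U')\le\kappa$. So $B_0L$ and $B_0RL'$ are both $O(\kappa^2/c_\eta)$-close to $U'$, and some $R'\in\bK_\eta$ sends the second to the first. Take $B=R'B_0R$.
\end{proof}

\subsection{Recurrence}
For an ergodic measure $\mu$, the theorem of Brin and Katok \cite{BK} states that, almost everywhere, the lower and upper limits of $-\frac1n\log\mu(B_n(x,r))$ increase to $h_\mu(f)$ as $r\to0$.

\begin{lemma}\label{l.apart}
Let $\mu$ be ergodic with $h=h_\mu(f)>0$, and let $\beta>0$. For almost every $x$ and all large $T$,
$$d(f^sx,f^tx)\ge e^{-\beta T}\qquad\text{whenever }0\le s<t\le T.$$
\end{lemma}

\begin{proof}
Put $b=\beta/(2\log\Theta)$, $\ell=\lfloor bT\rfloor$ and $\sigma=\min(h/2,bh/10)$. For small $r$, almost every point belongs, for some integer $C$, to the set $G$ of points $x$ such that
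$$\mu(B_n(x,r/2))\ge C^{-1}e^{-n(h+\sigma)},\qquad\mu(B_n(x,2r))\le Ce^{-n(h-\sigma)}\qquad\text{for all }n.$$
Fix $s<t\le T$ and let $A=\{x\in G:d(f^sx,f^tx)<e^{-\beta T}\}$. For $x\in A$ and $0\le j<\ell$ we have $d(f^{t+j}x,f^{s+j}x)\le e^{-\beta T/2}$. Using this repeatedly, we see that $f^{t+j}x$ is within $\ell e^{-\beta T/2}\le r/2$ of $f^ix$, for an index $i\in[s,t)$ that does not depend on $x$. Thus $A\cap B_t(x,r)\subset B_{t+\ell}(x,2r)$ for $x\in A$.

A maximal $(t,r)$-separated subset of $A$ has at most $Ce^{t(h+\sigma)}$ points. Hence $\mu(A)\le C^2e^{2\sigma T-\ell h/2}=O(e^{-bhT/4})$. Sum over $s,t,T$ and apply the Borel--Cantelli lemma.
\end{proof}

The next lemma is a form of the linear algebra behind Pugh's closing lemma \cite{PR}. We prove it because we shall need the sizes of the perturbation domains. The \emph{cube} of a basis $(e_j)$ is $\Pi=\{\sum x_je_j:|x_j|<1\}$.

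\begin{lemma}\label{l.pugh}
Let $(\mathcal E_i)_{i\ge0}$ be closed ellipsoids centered at $0\in\R^D$, and let $n\ge1$ and $0<\theta<1/2$. There are a rational basis $(e_j)$ with cube $\Pi$, disjoint sets $I_1,\dots,I_D$ of $n$ indices each, and numbers $m_i>0$, such that for $i\in I_j$ the set $m_i\mathcal E_i$ lies in $\Pi$ and contains a vector $v_i\in\frac12e_j+\theta\Pi$.
\end{lemma}

\begin{proof}
The conditions are open in the basis, so we may ignore rationality. We argue by induction on $D$. Rescale the $\mathcal E_i$ to have diameter one. A subsequence converges to a possibly degenerate ellipsoid $\mathcal E$, which spans a subspace $F\ne0$. Let $(u_j)$ be a basis of $F$ in which $\mathcal E$ is the unit ball, and let $F'$ be a complement of $F$.

Apply the induction hypothesis to the projections of the $\mathcal E_i$ to $F'$ along $F$, and lift the vectors obtained to $m_i\mathcal E_i$. Complete the basis of $F'$ with the vectors $\lambda u_j$. Here $\lambda$ is so large that the finitely many sets $m_i\mathcal E_i$ used so far have $F$-coordinates smaller than $\theta$. Finally, $\frac\lambda2\mathcal E$ is a compact subset of $\Pi$ containing each $\frac\lambda2u_j$. So large indices of the subsequence, with $m_i=\lambda/2$, serve for the new basis vectors.
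\end{proof}

\begin{lemma}\label{l.return}
Let $\mu$ be a non-atomic ergodic measure of $f$, let $\mu(G)>0$ and let $\eta>0$. There are $N_0\ge1$, $c>0$ and a sequence of values $\delta\to0$ with the following property. For each such $\delta$ there are an open set $V$ of diameter at most $\delta/c$ and a set $G'\subset G\cap V$ with $\mu(G')\ge c\delta^D$ such that:
\begin{itemize}
\item[a)] the sets $V,\dots,f^{N_0}(V)$ are disjoint, each $x\in G'$ has a first return time $T(x)$ to $V$, and $\inf_{G'}T\to\infty$ as $\delta\to0$;
\item[b)] for each $x\in G'$ there are points $a_i,b_i$ and radii $r_i\ge c\delta$, $0\le i<N_0$, with
\begin{gather*}
a_0=f^{T(x)}x,\qquad a_{i+1}=f(b_i),\qquad b_{N_0-1}=f^{N_0-1}x,\\
d(a_i,b_i)\le\eta r_i,\qquad B(a_i,2r_i)\subset f^i(V).
\end{gather*}
\end{itemize}
\end{lemma}

\begin{proof}
Work in a chart that meets $G$ in positive measure. By Besicovitch's differentiation theorem, there is a non-periodic point $z$ such that, for every rational cube $\Pi$, the density of $G$ in $z+\delta\Pi$ tends to $1$ and $\liminf_{\delta\to0}\delta^{-D}\mu(z+\delta\Pi)>0$.

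Apply Lemma~\ref{l.pugh} to $\mathcal E_i=\{v:|Df^i(z)v|\le1\}$, with $\theta$ small depending only on $D$, and with $n\ge7/(\theta\eta)$. Let $N_0$ exceed all the indices in the sets $I_j$. For the remaining $i<N_0$, choose any $m_i>0$ with $m_i\mathcal E_i\subset\Pi$.

Let $u,u'\in\Pi$. The vectors $\bar v_j=\frac2n\sum_{i\in I_j}v_i$ lie in $e_j+2\theta\Pi$. So $u'-u=\sum\sigma_j\bar v_j$, where $\sigma_j=u_j'-u_j+O(\theta)$ and $|\sigma_j|\le3$. Go from $u$ to $u'$ along a path $u^0,\dots,u^{N_0}$ whose step at time $i$ is $2\sigma_jv_i/n$ if $i\in I_j$, and zero otherwise. Up to an error $O(\theta)$, the $j$th coordinate stays between $u_j$ and $u_j'$. Therefore
$$u^{i+1}-u^i\in\tfrac6nm_i\mathcal E_i,\qquad u^i+3\theta m_i\mathcal E_i\subset\kappa\Pi,$$
where $\kappa=1+C\theta$ and $C$ depends only on $D$. We fix $\theta$ so that $\kappa^{D+1}\le9/8$.

Put $V=z+\kappa\delta\Pi$ and $V_0=z+\delta\Pi$. Let $G'$ be the set of points of $G\cap V_0$ whose first return to $V$ lies in $V_0$. For small $\delta$, a) holds because $z$ is not periodic. For b), take the path from $u=(f^{T(x)}x-z)/\delta$ to $u'=(x-z)/\delta$, and set
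$$a_i=f^i(z+\delta u^i),\qquad b_i=f^i(z+\delta u^{i+1}),\qquad r_i=\theta m_i\delta.$$
The required inequalities follow for small $\delta$ by linearizing $f^i$ at $z$.

Finally, there are arbitrarily small $\delta$ with $\mu(V)\le\kappa^{D+1}\mu(V_0)$. Otherwise $\mu(V_0)$ would be $O(\delta^{D+1})$ along a geometric sequence of scales. The first return map preserves $\mu|V$, so for these $\delta$ the points that return to $V\setminus V_0$ have measure at most $\mu(V_0)/8$. Thus $\mu(G')\ge\mu(V_0)/2\ge c\delta^D$.
\end{proof}

\section{Proof of Theorem~\ref{t.horseshoe}}\label{s.A}

For a point $y$ and a plane $L_0\subset T_yM$, write $L_t=Dg^t(y)L_0$. We say that $(y,L_0)$ is \emph{$Q$-regular up to time $T$} if
$$\df\big(Dg^{t-s}(g^sy),L_s\big)\le Q\qquad\text{for }0\le s\le t\le T.$$
We begin by bounding the volume of small dynamical balls around regular points.

\begin{lemma}\label{l.volume}
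Let $Q\ge T$ be large in terms of $M$ and $\Theta$. If $\|g\|_{C^2}\le Q$ and $(y,L_0)$ is $Q$-regular up to time $T$, then
$$\vol B_{T+1}(y,Q^{-7})\le|\det(Dg^T(y)|L_0)|^{-1}.$$
\end{lemma}

\begin{proof}
Let $g_t$ be $g$ read in the exponential charts at $g^ty$ and $g^{t+1}y$. On sequences $v=(v_0,\dots,v_T)$, with the supremum norm, consider
$$\Phi(v)=\big((v_{t+1}-g_t(v_t))_{t<T},\ \pr_{L_0^\perp}v_0,\ \pr_{L_T}v_T\big).$$
The linear map $D\Phi(0)$ is triangular. To invert it, solve forward in time for the components in $L_t^\perp$, and then backward in time for the components in $L_t$. By regularity, each of the two stages costs a factor at most $CTQ$. So $\|D\Phi(0)^{-1}\|\le CQ^4$.

On the ball $\|v\|<Q^{-7}$ we get $\|D\Phi(0)^{-1}D\Phi(v)-I\|\le CQ^{-2}$. The dimension of the space is at most $2DQ$. Hence $\Phi$ is injective on this ball, and $|\det D\Phi(v)|\ge\frac12|\det D\Phi(0)|$.

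Restrict to orbits, for which the first group of components vanishes. The map $\Psi\colon v_0\mapsto(\pr_{L_0^\perp}v_0,\pr_{L_T}v_T)$ is then injective on $B_{T+1}(y,Q^{-7})$. Its Jacobian is $|\det D\Phi(v)|$, which equals $|\det(Dg^T(y)|L_0)|$ at the origin. The image of $\Psi$ has volume at most $CQ^{-7D}$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.horseshoe}]
By the variational principle, it suffices to take an ergodic measure $\mu$ with $h=h_\mu(f)>0$ and to find a smooth map in $\cU$ with $\hor>h-\eps$.

In the symplectic case let $l=d$. Otherwise let $l$ be the number of positive exponents of $\mu$; by Ruelle's inequality for $f$ and $f^{-1}$, we have $1\le l<D$. In all cases $\lambda_l\ge0\ge\lambda_{l+1}$, so
\begin{equation}\label{e.defect}
\frac1N\int\log^+\df(Df^N)\,d\mu\longrightarrow0.
\end{equation}

Below, $C$ denotes constants that depend only on $M$ and $\Theta$. Fix $\eta<1/10$ small enough in terms of $\cU$, fix a small $\gamma>0$, and put $\beta=\eta\gamma/(10D)$. Then fix $N$ so large that the quantity in \eqref{e.defect} is less than $\beta$ and that $c_\eta/2$ and $N^{-2}$ exceed $e^{-\beta N}$. For a large integer $T$, to be chosen, we write
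$$\rho=e^{-2\beta T},\qquad Q=e^{3\beta T},\qquad n=\lfloor\gamma T\rfloor,\qquad k=\lceil T/N\rceil.$$
The symbols $O$ and $o$ refer to $T\to\infty$ with all other choices fixed. Note that
\begin{equation}\label{e.scales}
Q^7=o(\Theta^n),\qquad Q^2=o(e^{\eta n/D}).
\end{equation}

\medskip\noindent\emph{Step 1: many first returns.}
Use the Brin--Katok theorem, Lemma~\ref{l.apart}, and Birkhoff's theorem for $f^N$. They give $\bar r>0$ and a set $G$ of positive measure such that, for all large $T$ and all $x\in G$, the points $x_t=f^tx$ satisfy
\begin{gather}
\mu(B_T(x,\bar r))\le e^{-T(h-\gamma)},\label{e.bk}\\
d(x_s,x_t)\ge e^{-\beta T}\quad\text{for }0\le s<t\le2T,\label{e.apart}\\
\sum_{i<k}\log^+\df(Df^N(x_{iN}))\le\beta T.\label{e.sum}
\end{gather}
Apply Lemma~\ref{l.return} with $\delta$ small. There is $T$ such that $G_T=\{x\in G':T(x)=T\}$ has measure at least $c\delta^D/(2T^2)$. This $T$ tends to infinity as $\delta\to0$. By \eqref{e.apart} we have $e^{-\beta T}\le\delta/c$. Hence $\rho=o(\delta)$ and $\mu(G_T)\ge e^{-C\beta T}$. By \eqref{e.bk}, a maximal $(T,\bar r)$-separated set $E\subset G_T$ satisfies
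$$\#E\ge e^{T(h-C\gamma)}.$$

\medskip\noindent\emph{Step 2: random smoothing.}
Let $\{p_j\}$ be a maximal $\rho$-separated subset of $M$. Choose independent random diffeomorphisms $\tau_j$ as follows. With probability $1-1/N$, let $\tau_j$ be the identity. Otherwise, call $j$ \emph{active} and let $\tau_j$ be given by Lemma~\ref{l.local}, supported in $B(p_j,8\rho)$ and equal to $v\mapsto R_jv+b_j$ on $B(p_j,4\rho)$. Here $R_j\in\bK_\eta$ and $b_j\in B(0,5\eta\rho)$ are independent and uniformly distributed.

Let $\tau$ be the composition of the $\tau_j$ in a fixed order, and put $g=f_\rho\circ\tau$. The supports have bounded overlap and $\eta$ is small, so $\tau$ moves points by less than $\rho$, and
\begin{equation}\label{e.g}
d_{C^0}(g,f)=O(\rho),\qquad d_{C^1}(g,f)\le C\eta,\qquad\|g\|_{C^2}=O(1/\rho).
\end{equation}

Fix $x\in E$. Give each $y\in B(x,\eta\rho)$ a plane $L_0$, constant in a chart, and put $y_t=g^ty$. Let $t=iN$ with $i<k$, and suppose that $y_t\in B(x_t,\eta\rho)$. Take an index $j$ with $d(p_j,x_t)\le\rho$, chosen in terms of $x_t$ only. Put $A=Df^N(x_t)$, and identify nearby tangent spaces through $\chi_{p_j}$. We call the $i$th block \emph{successful} if:
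\begin{itemize}
\item[(i)] $j$ is the only active index whose center lies within $10\rho$ of $y_t$;
\item[(ii)] $R_j$ satisfies the conclusion of Lemma~\ref{l.rotate} for $A$ and $L_t$;
\item[(iii)] $z=\tau(y_t)$ lies in $B(x_t,\eta\rho)$ and $f_\rho^Nz$ lies in $B(x_{t+N},\eta\rho)$;
\item[(iv)] no active index has its center within $10\rho$ of $f_\rho^sz$, for $0<s<N$.
\end{itemize}
In that case $y_{t+N}=f_\rho^Nz\in B(x_{t+N},\eta\rho)$, and $Dg^N(y_t)=AR_j+o(1)$.

As long as the blocks are successful, $d(y_s,x_s)=O(\rho)$. So the step from time $s$ to time $s+1$ involves only indices with centers within $e^{-\beta T}/3$ of $x_s$. By \eqref{e.apart}, these sets of indices are disjoint for different $s$. Each step thus uses new independent variables.

Conditionally on the past, (i) has probability at least $1/(CN)$, and then (ii) has probability at least $1/2$. Given $R_j$, the point $z$ is uniformly distributed in a ball of radius $5\eta\rho$ that contains $B(x_t,\eta\rho)$. On this ball, $f_\rho^N$ is $o(\rho)$-close to the affine map $x_t+v\mapsto x_{t+N}+Av$, by Lemma~\ref{l.smooth} and because $f$ is $C^1$. So (iii) has probability at least $1/(Cw(A))$. Given $z$, condition (iv) concerns at most $CN$ further indices and has probability at least $1/C$. Since $N$ is large, the block is successful with conditional probability at least $e^{-\beta N}/w(A)$.

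Let $Y_x$ be the set of $y\in B(x,\eta\rho)$ for which all $k$ blocks are successful, and let $W_x=\prod_{i<k}w(Df^N(x_{iN}))$. We have shown that $\bE\vol(Y_x)\ge e^{-C\beta T}/W_x$. Summing over $x$, we can fix a realization $g$ such that
\begin{equation}\label{e.mean}
\sum_{x\in E}W_x\vol(Y_x)\ge e^{-C\beta T}\,\#E.
\end{equation}

Let $y\in Y_x$. On each block, the inequalities of Lemma~\ref{l.rotate} hold for $Dg^N(y_t)$ and $L_t$, with $c_\eta/2$ in place of $c_\eta$. By \eqref{e.sum} and submultiplicativity, all defects along the segment are at most $\Theta^{2N}e^{\beta Nk}e^{\beta T}\le Q$. So $(y,L_0)$ is $Q$-regular up to time $T$. Since $w(A)\le s_1\cdots s_l\max(1,\df(A))^D$, we also have
$$|\det(Dg^T(y)|L_0)|\ge e^{-C\beta T}W_x.$$
By Lemma~\ref{l.volume}, a maximal $(T+1,Q^{-7})$-separated subset of $Y_x$ has at least $e^{-C\beta T}W_x\vol(Y_x)$ points. Points from different sets $Y_x$ are $(T,\bar r/2)$-separated. In view of \eqref{e.mean}, we obtain a $(T+1,Q^{-7})$-separated set $Y\subset\bigcup_xY_x$ with
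$$\#Y\ge e^{T(h-C\gamma)}.$$

\medskip\noindent\emph{Step 3: closing all the segments at once.}
Put $\iota=\Theta^{-16n}$. The bundle of planes is a compact manifold, so it splits into at most $e^{C\gamma T}$ cells of diameter at most $\iota$. Hence there is $Y'\subset Y$, still with $\#Y'\ge e^{T(h-C\gamma)}$, on which the pairs $(y_n,L_n)$ lie in one cell and the pairs $(y_T,L_T)$ lie in one cell. Fix $y^*\in Y'\cap Y_{x^*}$, with planes $L^*_t$.

Take $a_i,b_i,r_i$ from Lemma~\ref{l.return} for $x^*$. We precompose $g$ with translations given by Lemma~\ref{l.local} in the balls $B(a_i,r_i)$, and follow the orbit of $y^*_T$. At step $i$ it is within $O(\rho)$ of $a_i$. We move it to $b_i$ if $i<N_0-1$, and to $y^*_{N_0-1}$ if $i=N_0-1$. As $\rho=o(\delta)$, each displacement is at most $2\eta r_i$. The new orbit of $y_T^*$ reaches $y^*_{N_0}$ after $N_0$ steps, and the derivative sends $L^*_T$ to some plane $L'$.

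Next apply Lemma~\ref{l.head} to the maps $Dg(y^*_t)$, $N_0\le t\le n-2$, and to the planes $L^*_{N_0}$ and $L'$. Realize the resulting linear maps by Lemma~\ref{l.local} in the balls $B(y^*_t,\rho)$, $N_0\le t<n$, keeping the centers fixed.

These perturbations do not interfere with one another or with the segments. Indeed, for $x\in E$ and $N_0\le t<T$, the point $x_t$ lies outside $\bigcup_{i<N_0}f^i(V)$, because $T$ is its first return time. So for $y\in Y'$ and these $t$, the ball $B(y_t,\rho)$ misses the balls $B(a_i,r_i)$. The balls $B(y^*_s,\rho)$ are pairwise disjoint by \eqref{e.apart}. Finally, $d(y_s,y^*_s)\le\Theta^n\iota=o(\rho)$ for $s\le n$. So \eqref{e.apart}, applied to the point of $E$ followed by $y$, shows that $y_t\notin B(y^*_s,2\rho)$ for $s<n\le t<T$.

We obtain a smooth map $\tilde g$, which is $C\eta$-close to $f$ in $C^1$ and hence lies in $\cU$, with $\|\tilde g\|_{C^2}\le Q$. It coincides with $g$ near each \emph{tail} $(y_t)_{n\le t<T}$, $y\in Y'$. The \emph{head} $(\tilde g^ty^*_T)_{0\le t<n}$ satisfies $\tilde g^n(y^*_T)=y^*_n$. Its derivative $B$ sends $L^*_T$ to $L^*_n$, and by \eqref{e.scales}
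\begin{equation}\label{e.head}
\df(B,L^*_T)=O(Qe^{-\eta n/D})\le1/(2Q).
\end{equation}

\medskip\noindent\emph{Step 4: shadowing.}
Given any bi-infinite sequence in $Y'$, write down the corresponding tails, each preceded by the head. This gives a pseudo-orbit $(z_t)$ of $\tilde g$, equipped with planes $L_t$, with jumps of size at most $\iota$ in the bundle of planes. Let $A_t=D\tilde g(z_t)$. At a jump, compose it with an isometry that is $C\iota$-close to parallel transport, so that $A_tL_t=L_{t+1}$ for all $t$.

By \eqref{e.head} and regularity, a full period has defect at most $1/2$. A part of a period has defect at most $\Theta^nQ$. Hence
$$\df(A_{t-1}\cdots A_s,L_s)\le\Theta^{3n}\,2^{-(t-s)/T}\qquad\text{for }s\le t.$$
Consider the operator $(\mathcal Lv)_t=v_{t+1}-A_tv_t$ on bounded sequences. Solving forward on the quotients and backward on the planes, as in Lemma~\ref{l.volume}, we see that it is invertible and that $\|\mathcal L^{-1}\|\le C(T\Theta^{3n})^2\le\Theta^{7n}$.

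The map $\Phi(v)_t=v_{t+1}-\exp_{z_{t+1}}^{-1}\tilde g(\exp_{z_t}v_t)$ satisfies $\|\Phi(0)\|\le\iota$ and $\|D\Phi(v)-\mathcal L\|\le C\iota+CQ\|v\|$. So $v\mapsto v-\mathcal L^{-1}\Phi(v)$ is a $\frac12$-contraction of the ball of radius $2\Theta^{-9n}$ into itself. Its fixed point $v$ is an orbit of $\tilde g$ shadowing $(z_t)$, and $\|D\Phi(v)^{-1}\|\le2\Theta^{7n}$. A uniform bound on this inverse gives an exponential dichotomy with uniform constants \cite[Theorem 7.6.5]{He}. The closure $X$ of the union of all these orbits is therefore a hyperbolic set.

Two distinct points of $Y'$ are $Q^{-7}$ apart at some time $t\le T$. This time lies in the tail, since they are $\Theta^n\iota$-close for $t\le n$ and for $t=T$. The shadowing distance is $o(Q^{-7})$. Thus
$$\htop(\tilde g|X)\ge\frac1T\log\#Y'\ge h-C\gamma.$$
Near any hyperbolic set there are horseshoes with almost as much entropy \cite[Proposition 8.7]{ACW}. As $\gamma$ is arbitrary, the theorem is proved.
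\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.generic}]
The continuity points of the lower semicontinuous function $\hor$ form a residual set. Let $f$ be one of them. Theorem~\ref{t.horseshoe}, applied to all maps near $f$, gives
$$\limsup_{g\to f}\htop(g)\le\limsup_{g\to f}\hor(g)=\hor(f)\le\liminf_{g\to f}\htop(g),$$
where $g=f$ is allowed in the limits. This proves a) and b). For c), approximate $f$ by smooth maps, which are homotopic to $f$. They satisfy the inequality by Yomdin's theorem \cite{Yo}, and b) lets us pass to the limit.
\end{proof}

\section{The entropy formula: proof of Theorem~\ref{t.formula}}\label{s.B}

From now on $\omega$ is symplectic. For $g\in\ph(m)$ put
$$P(g)=\sup_\mu\big\{h^u_\mu(g)+\Lambda^c(g,\mu)\big\},\qquad P^c(g)=\sup_\mu\Lambda^c(g,\mu),$$
where $\mu$ runs over the invariant probability measures. We use the following known facts.

\begin{itemize}
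\item[(F1)] The function $(g,\mu)\mapsto h^u_\mu(g)$ is upper semicontinuous for the $C^1$ and weak-$*$ topologies \cite[Theorem A]{Ya}. It is affine in $\mu$, and $h^u_\mu\le h_\mu$ \cite{HHW}.
\item[(F2)] If $g$ is $C^2$ and $\mu$ is ergodic, then $h_\mu(g)\le h^u_\mu(g)+\Lambda^c(g,\mu)$; see \cite{LY} and \cite[Corollary A.1]{HHW}. For $m=d$ this is Ruelle's inequality.
\item[(F3)] For generic $f\in\dw$, the exponents of any ergodic measure are limits of the exponents of a sequence of periodic orbits; see \cite[Theorem 3.8]{ABC} and, for the symplectic case, \cite[Section 2.1]{C}.
\end{itemize}

The function $\Lambda^c(g,\mu)=\inf_n\frac1n\int\log w(Dg^n|E^c)\,d\mu$ is also upper semicontinuous, and it is affine in $\mu$. Hence $P$ and $P^c$ are upper semicontinuous on $\ph(m)$, and both suprema are attained at ergodic measures.

Theorem~\ref{t.bcf} accounts for the measures with $h^u_\mu=0$. The others are handled by the following proposition, which is the main step in the proof.

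\begin{proposition}\label{p.main}
Let $0<m<d$, and let $\cU\subset\ph(m)$ be a non-empty open set on which $\htop\le H$. For every $\eps>0$ there is $g\in\cU$ such that
$$h^u_\mu(g)+\Lambda^c(g,\mu)\le H+\eps$$
for every ergodic measure $\mu$ of $g$ with $h^u_\mu(g)>0$.
\end{proposition}

Its proof is given in Section~\ref{s.main}.

\begin{proof}[Proof of Theorem~\ref{t.formula}]
Let $\mathcal R$ be the set of $f\in\bigcup_m\ph(m)$ that are continuity points of $P$ and satisfy the conclusions of Corollary~\ref{c.generic}, Theorem~\ref{t.bcf} and (F3). This set is residual. Fix $f\in\mathcal R\cap\ph(m)$.

Smooth maps $g$ near $f$ satisfy $\htop(g)\le P(g)$ by (F2). Both sides are continuous at $f$, so $\htop(f)\le P(f)$.

For the reverse inequality, the case $m=0$ follows from $h^u_\mu\le h_\mu$. If $m>0$, then Theorem~\ref{t.bcf} and (F3) give $P^c(f)\le\htop(f)$, which settles the case $m=d$. Let $0<m<d$ and $\eps>0$, and put $H=\htop(f)+\eps$. On a small neighborhood $\cU$ of $f$ we have
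$$\htop\le H,\qquad P^c\le H,\qquad P\ge P(f)-\eps.$$
Take $g\in\cU$ from Proposition~\ref{p.main}. For its ergodic measures, $h^u_\mu+\Lambda^c$ is at most $H+\eps$ if $h^u_\mu>0$, and at most $P^c(g)\le H$ if $h^u_\mu=0$. Thus $P(f)\le P(g)+\eps\le\htop(f)+3\eps$.
\end{proof}

\section{Properties of strong unstable manifolds}\label{s.leaves}

Let $g_0\in\ph(m)$, $0<m<d$, and let $u=d-m=\dim E^u$. We now use a smooth metric adapted to the splitting of $g_0$ \cite{Go}. Choose a thin cone field around $E^u$ and a small $C^1$ neighborhood $\cU_0$ of $g_0$. The maps in $\cU_0$ preserve the cone field and expand its vectors by a factor $\lambda>1$. We write $W^u_r(y)$ for the ball of radius $r$ in the strong unstable leaf of $y$.

The leaves depend on the whole past, so we first approximate them by objects that depend on finitely many iterates. Fix a smooth field $F$ of $u$-dimensional subspaces in the interior of the cones, and a small $r>0$. Put $\Sigma_x=\exp_x\{v\in F(x):|v|\le r\}$. For $g\in\cU_0$ and an integer $K$, chosen below, let
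$$\Delta_n(g,x)=\{g^{Kn}(s):\ s\in\Sigma_x,\ d(g^ts,g^tx)\le r\text{ for }0\le t\le Kn\}.$$
We equip this set with the $u$-dimensional volume of $g^{Kn}(\Sigma_x)$.

This volume is bounded independently of $g$, $x$ and $n$. Indeed, extend $\Sigma_x$ to the disc of radius $4\Theta r$. In each of its iterates, the intrinsic ball of radius $2\Theta r$ around $g^tx$ is a graph of small slope, on which intrinsic and ambient distances differ by a factor less than $2$. By induction on $t$, the points $g^ts$ in the definition stay in the intrinsic ball of radius $2r$.

\begin{lemma}\label{l.leaf}
There are $K,K'\ge1$ and $c>0$ with the following property. Let $g\in\cU_0$ be $C^2$, let $n$ be large, and let $y_0\in M$ and $x\in B(g^{-Kn}y_0,e^{-K'n})$. Then $d(g^{t+Kn}x,g^ty_0)\le e^{-n}$ for $-Kn\le t\le0$. Moreover, there is an embedding $\pi\colon W^u_{r/4}(y_0)\to\Delta_n(g,x)$, with Jacobian at least $c$, such that
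$$d(g^t\pi(y),g^ty)\le e^{-n}\qquad\text{for }-Kn\le t\le n.$$
\end{lemma}

\begin{proof}
Suppose first that $x=x_*:=g^{-Kn}y_0$. In charts along the orbit, consider graphs over $E^u$ that pass through the origin and have small slope. By domination, the graph transform contracts the distance $\sup|\phi(v)-\phi'(v)|/|v|$ uniformly \cite[\S5]{HPS}. So there is $\sigma>0$, depending only on $\cU_0$, such that $g^{Kn}(\Sigma_x)$ contains a graph $e^{-\sigma Kn}$-close to $W^u_{r/4}(y_0)$. Let $\pi$ be the map between these two graphs along $E^s\oplus E^c$. Its Jacobian is bounded below.

Put $b=\sigma/(2\log\Theta)$. For $|t|\le bKn$, the points $g^t\pi(y)$ and $g^ty$ are $e^{-\sigma Kn/2}$-close. For $-Kn\le t\le-bKn$, both are within $\lambda^{-bKn}$ of $g^ty_0$. If $K$ is large, this gives the bound $e^{-2n}$ on the whole range $-Kn\le t\le n$.

For general $x$, the disc $\Sigma_x$ is the image of $\Sigma_{x_*}$ under a map that is $O(e^{-K'n})$-close in $C^1$ to the inclusion. The $C^2$ norm of $g^t$ is $O(\Theta^{3|t|})$. So if $K'$ is large in terms of $K$ and $\Theta$, transporting $\pi$ by this map changes the orbits by at most $e^{-2n}$, and the Jacobian by a factor $1+o(1)$. The estimate on the orbit of $x$ follows in the same way. Together these bounds show that $\pi$ takes values in $\Delta_n(g,x)$.
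\end{proof}

Next we show that positive unstable entropy gives many tuples of points on one leaf whose orbits avoid one another. Fix $0<\eps_1<\eps<1$, and put
$$a=e^{-\eps n},\qquad\rho=e^{-\eps_1n},\qquad U(y)=g^{-n}\big(W^u_a(g^ny)\big).$$

\begin{lemma}\label{l.tuples}
Let $g\in\cU_0$ be $C^2$ and let $q\ge1$. Let $\mu$ be ergodic with $h^u=h^u_\mu(g)>0$, and write $\Lambda^c=\Lambda^c(g,\mu)$ and $\Lambda^u=\int\log|\det Dg|E^u|\,d\mu$. There is $y_0\in M$ such that, for all large $n$, there is a family of at least $e^{nq(h^u-2\eps)}$ tuples $(y_1,\dots,y_q)$ of points of $W^u_{r/8}(y_0)$ with the following properties:
\begin{itemize}
\item[a)] $d(g^ty_i,y_j)\ge2\rho$ for $0\le i\le q$, $1\le j\le q$ and $-Kn\le t\le n$, unless $i=j$ and $t=0$;
\item[b)] the products $U(y_1)\times\dots\times U(y_q)$ are pairwise disjoint;
\item[c)] $\vol U(y_i)\ge e^{-n(\Lambda^u+(u+2)\eps)}$ for $1\le i\le q$;
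\item[d)] if $1\le i\le q$ and $d(g^ty',g^ty_i)\le2a$ for $0\le t\le n$, then $w(Dg^n(y'))\ge e^{n(\Lambda^u+\Lambda^c-\eps)}$.
\end{itemize}
\end{lemma}

\begin{proof}
We first check that, for almost every point $y$ and all large $n$, conditions c) and d) and the case $i=j$ of a) hold with $y_i=y$. For a), apply Lemma~\ref{l.apart} to $g$ and $g^{-1}$. Condition c) follows from Birkhoff's theorem and the continuity of the unstable Jacobian.

For d), the top exponent of the cocycle $A_t=\bigwedge^dDg(g^ty)$ is $\Lambda=\Lambda^u+\Lambda^c$. Put $\sigma=\eps/4$. By Oseledets' theorem, with tempered constants, for large $n$ we have
$$\|A_{n-1}\cdots A_0\|\ge e^{n(\Lambda-\sigma)},\qquad\|A_{t-1}\cdots A_s\|\le e^{\sigma n+\Lambda(t-s)}\quad(0\le s\le t\le n).$$
Replacing $y$ by $y'$ changes each factor by $O(a)$. Expanding the product, we see that it changes by at most
$$e^{n(\Lambda+\sigma)}\big((1+O(ae^{\sigma n}))^n-1\big)=O(ne^{n(\Lambda-2\sigma)}),$$
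and d) follows.

By \cite[\S7.2]{LY}, $h^u$ is the local entropy of the conditional measures of $\mu$ on strong unstable leaves. That is, almost everywhere, the lower exponential decay rate of the conditional measure of $g^{-n}W^u_{r'}(g^ny)$ tends to $h^u$ as $r'\to0$. Put $\eps'=\min(\eps,h^u/2)$. We can then find $r'>0$, a conditional measure $\nu$, a point $y_0$, and a set $G\subset W^u_{r/8}(y_0)$ with $\nu(G)>0$, such that the properties above hold uniformly on $G$ and
\begin{equation}\label{e.local}
\nu\big(g^{-n}W^u_{r'}(g^ny)\big)\le e^{-n(h^u-\eps')}\qquad\text{for }y\in G\text{ and large }n.
\end{equation}

Let $\ell=\lfloor\eps_1n/(2\log\Theta)\rfloor$. If a ball of radius $2\rho$ contains $y\in G$, its intersection with $G$ lies in $g^{-\ell}W^u_{r'}(g^\ell y)$. By \eqref{e.local}, this intersection has $\nu$-measure at most $e^{-\ell h^u/2}$. For $i\ne j$ and given $y_i$, condition a) only asks $y_j$ to avoid $O(n)$ such balls. So the tuples in $G^q$ satisfying a) have $\nu^q$-measure at least $\nu(G)^q/2$.

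Among these tuples, choose a maximal family such that any two have, for some $i$, their $i$th points at leaf distance at least $r'$ after $n$ iterates. This family satisfies b). By \eqref{e.local} it has at least $\frac12\nu(G)^qe^{nq(h^u-\eps)}$ elements.
\end{proof}

\section{Proof of Proposition~\ref{p.main}}\label{s.main}

We define an integral $I_n(g)$ over tuples of points on a common approximate leaf. We show that it is small after a random perturbation, and that it is large whenever $h^u_\mu+\Lambda^c$ is large. Fix $0<\eps<1$.

Let $Z_n(g)=\int_Mw(Dg^n(x))\,dx$. Kozlovski's theorem \cite{Ko} states that $\frac1n\log Z_n(g)\to\htop(g)$ for every $C^\infty$ map $g$. So the smooth maps in $\cU$ are covered by the closed sets
$$\{g:Z_n(g)\le e^{n(H+\eps)}\text{ for all }n\ge n_0\},\qquad n_0\ge1.$$
By Baire's theorem, one of them has interior in $\diff^\infty_\omega(M)$. It therefore contains the set $\mathcal V$ of all smooth symplectic maps in an open $C^R$ ball around some $g_0\in\cU$, for some finite $R\ge2$.

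We use the notation and the metric of Section~\ref{s.leaves} for this $g_0$. The change of metric affects $Z_n$ only by a bounded factor. Shrink the ball so that the $C^R$ closure $\mathcal X$ of $\mathcal V$ lies in $\cU\cap\cU_0$. Then $\mathcal X$ is a Baire space. Choose
$$\eps_1=\eps/(R+1),\qquad q\ge2dK'/\eps,$$
so that $a=\rho^{R+1}$.

For $g\in\mathcal X$ and $x\in M$, let $\Omega_n(g,x)$ be the set of tuples $(y_1,\dots,y_q)\in\Delta_n(g,x)^q$ such that, for all $i$ and $j$,
\begin{equation}\label{e.avoid}
\begin{aligned}
d(g^ty_i,y_j)&\ge\rho&&\text{for }-Kn\le t\le n,\text{ unless }i=j\text{ and }t=0,\\
d(g^tx,y_j)&\ge\rho&&\text{for }0\le t\le Kn.
\end{aligned}
\end{equation}
Define
$$I_n(g)=\int_M\int_{\Omega_n(g,x)}\prod_{i=1}^qw(Dg^n(y_i))\;dy_1\cdots dy_q\,dx.$$
Pull the inner integral back to $\Sigma_x^q$. The integrand is then continuous in $g$, and the domain is given by closed conditions. By Fatou's lemma, $I_n$ is upper semicontinuous on $\mathcal X$.

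\begin{lemma}\label{l.upper}
For every $g\in\mathcal V$ and all large $n$ there is $g_n\in\mathcal V$ with
$$I_n(g_n)<e^{nq(H+(4d+2)\eps)},$$
and $g_n\to g$ in the $C^R$ topology.
\end{lemma}

\begin{proof}
Here $C$ denotes constants independent of $n$. Let $\{p_j\}$ be a maximal $\rho/20$-separated set; it has at most $C\rho^{-2d}$ points. Let the vectors $\theta_j$ be independent and uniformly distributed in the unit ball of $\R^{2d}$. By Lemma~\ref{l.local} there are symplectic maps $\tau_j$, supported in $B(p_j,\rho/4)$, equal to the translation by $a\theta_j$ on $B(p_j,\rho/8)$, and equal to the identity when $\theta_j=0$.

Let $\tau_\theta$ be their composition in a fixed order, and let $g_\theta=g\circ\tau_\theta$. By bounded overlap, $\tau_\theta$ moves points by $O(a)$ and is $O(a\rho^{-R})=O(\rho)$-close to the identity in $C^R$. So all the maps $g_\theta$ lie in $\mathcal V$ for large $n$, and it suffices to bound the expectation of $I_n(g_\theta)$.

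Fix $x$ and indices $j_1,\dots,j_q$. Let $\Omega'$ be the part of $\Omega_n(g_\theta,x)$ where $y_i\in B_i:=B(p_{j_i},\rho/20)$ for every $i$. By \eqref{e.avoid}, we need only consider indices whose centers are at least $0.9\rho$ apart. Fix all the variables except $\theta_{j_1},\dots,\theta_{j_q}$, and let $g'$ be the map obtained by setting these $q$ variables to zero.

Consider a tuple in $\Omega'$. By \eqref{e.avoid}, the maps $g_\theta$ and $g'$ coincide near the points $g_\theta^ty_i$ with $-Kn\le t\le n$, $t\ne0$, and near the points $g_\theta^tx$ with $0\le t\le Kn$. It follows that $y_i\in\Delta_n(g',x)$, with the same volume element, and that
$$w(Dg_\theta^n(y_i))\le C\,w\big(D(g')^{n-1}(g_\theta y_i)\big).$$
The integral over $\Omega'$ is thus at most
\begin{equation}\label{e.product}
\prod_{i=1}^q\ C\int_{\Delta_n(g',x)\cap B_i}w\big(D(g')^{n-1}(g_\theta y)\big)\,dy.
\end{equation}

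For $y\in B_i$, the point $g_\theta y$ depends only on $\theta_{j_i}$ among the $q$ free variables. It is the image under a fixed volume-preserving map of a point translated by $a\theta_{j_i}$. So its distribution has density at most $Ca^{-2d}$. The factors in \eqref{e.product} are therefore independent. As $\Delta_n(g',x)$ has bounded volume and $g'\in\mathcal V$, each has expectation at most
$$Ca^{-2d}Z_{n-1}(g')\le Ca^{-2d}e^{n(H+\eps)}.$$
Integrating over the other variables and over $x$, and summing over $j_1,\dots,j_q$, we obtain
$$\bE\,I_n(g_\theta)\le C\big(C\rho^{-2d}a^{-2d}e^{n(H+\eps)}\big)^q.$$
Since $\rho\ge a=e^{-\eps n}$, this proves the lemma.
\end{proof}

\begin{lemma}\label{l.lower}
If $g\in\mathcal X$ and $\mu$ is ergodic with $h^u_\mu(g)>0$, then for all large $n$
$$I_n(g)\ge e^{nq(h^u_\mu(g)+\Lambda^c(g,\mu)-(d+7)\eps)}.$$
\end{lemma}

\begin{proof}
Take $y_0$ and the tuples given by Lemma~\ref{l.tuples}. For $x\in B(g^{-Kn}y_0,e^{-K'n})$, take $\pi$ from Lemma~\ref{l.leaf}. For $-Kn\le t\le n$, the orbit of any point of $\pi(U(y_i))$ stays within $a+e^{-n}\le2a$ of the orbit of $y_i$.

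Since $a=o(\rho)$, item a) of Lemma~\ref{l.tuples} shows that each product $\prod_i\pi(U(y_i))$ lies in $\Omega_n(g,x)$. These products are disjoint by b). By c) and d), each contributes at least $\big(c\,e^{n(\Lambda^c-(u+3)\eps)}\big)^q$ to the inner integral. There are at least $e^{nq(h^u-2\eps)}$ of them. Finally, $x$ ranges over a ball whose volume is at least a constant times $e^{-2dK'n}\ge e^{-nq\eps}$. Multiplying these bounds and using $u<d$ gives the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.main}]
For each $n_1$, consider the set of $g\in\mathcal X$ such that $I_n(g)<e^{nq(H+(4d+2)\eps)}$ for some $n\ge n_1$. It is open by upper semicontinuity, and dense by Lemma~\ref{l.upper}. By Baire's theorem, some $g\in\mathcal X\subset\cU$ satisfies this inequality for infinitely many $n$. Comparing with Lemma~\ref{l.lower}, we get
$$h^u_\mu(g)+\Lambda^c(g,\mu)\le H+(5d+9)\eps$$
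for every ergodic measure $\mu$ of $g$ with $h^u_\mu(g)>0$. As $\eps$ was arbitrary, the proposition follows.
\end{proof}

\end{document}
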